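\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ker}{Ker}

\title{The eta invariant and interacting domain-wall fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that domain-wall fermions with a gauge anomaly on the sphere \emph{cannot be gapped by interactions}.
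Take Wilson fermions on $\Z^d$, $d\ge2$, in any representation of a compact Lie group, and allow arbitrary symmetric short-range interactions and extra degrees of freedom near the wall.
If there is a gapped symmetric ground state, then the exponentiated eta invariant is trivial for every gauge field on $S^d\times S^1$; for odd $d$, with time reversal, the index is even.
This covers Witten's $SU(2)$ anomaly and the non-abelian parity anomaly as well as the perturbative anomaly.
Only a spectral gap is assumed, so topologically ordered walls are excluded too, and we obtain a power-law bound on the gap in finite volume.
The proof constructs a vacuum line bundle over families of gauge fields for an arbitrary gapped Hamiltonian.
\end{abstract}

\maketitle

\section{Introduction}

A Dirac fermion whose mass changes sign across a hypersurface binds a massless fermion to that hypersurface~\cite{Kaplan}.
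Fukaya, Furuta, Matsuo, Onogi, Yamaguchi and Yamashita~\cite{FFMOYY} proved that the eta invariant of such a domain-wall operator computes the Atiyah-Patodi-Singer index~\cite{APS}, and their formula has since been carried to the lattice~\cite{AokiAPS}.
Their motivation was the picture~\cite{Witten16} in which the eta invariant is the anomaly of the edge modes and explains why these modes must exist.

These theorems concern one-particle operators, whereas the point of an anomaly is that it should survive \emph{interactions}.
The difference matters.
Strong interactions are expected to gap some edge modes that are protected in the free theory, and this is the basis of one approach to lattice chiral gauge theories~\cite{EP,Wen,RT}.
A wall may also become gapped by developing topological order, even when it is anomalous~\cite{WS}.
In this paper we show that an anomaly on the sphere rules out both possibilities.

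We first say what we mean by an anomaly.
Let $G$ be a compact Lie group, not necessarily connected, and let $R=R_+\oplus R_-$ be a unitary representation, whose summands will give edge modes of opposite chirality.
Give $S^d\times S^1$ a standard product metric and either spin structure.
For a principal $G$-bundle with connection on it, let $D_{R_\pm}$ be the twisted Dirac operators.
Write $\xi=(\eta+\dim\Ker)/2$ and set
\begin{equation}\label{eq:Z}
Z_R:=\begin{cases}
\exp 2\pi i\big(\xi(D_{R_+})-\xi(D_{R_-})\big)&\text{if $d$ is even},\\
(-1)^{\Ind D_{R_+}-\Ind D_{R_-}}&\text{if $d$ is odd}.
\end{cases}
\end{equation}
We call $R$ \emph{anomalous} if $Z_R\ne1$ for some such data.

Now consider a Hamiltonian on $\Z^d$ which is that of free Wilson fermions in $R$, with masses of opposite sign, in two balls of radius $L$.
Everywhere else it is arbitrary, provided that it is short-ranged and invariant under $G$, and under time reversal if $d$ is odd.
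Our main result, Theorem~\ref{thm:main}, is that for anomalous $R$ the gap $\Delta$ above any symmetric ground state satisfies
\begin{equation}\label{eq:bound}
\Delta\le L^{-\frac1{d+1}+o(1)}.
\end{equation}
An infinite wall therefore has no gapped symmetric ground state.
The wall has spacetime dimension $d$, and the following cases are included.
\begin{enumerate}
\item $d=4$: Weyl fermions with a cubic anomaly, with Witten's $SU(2)$ anomaly~\cite{Witten82}, or with a discrete symmetry that is violated by instantons.
For simply connected $G$, a gap forces the exponentiated eta invariant to be trivial on \emph{every} closed spin five-manifold (Corollary~\ref{cor}).
\item $d=3$, $G=SU(2)$, $R=\C^2$: the surface of the topological superconductor of class CI.
This is the symmetry-enforced gaplessness predicted by Wang and Senthil~\cite{WS}.
\end{enumerate}

For global anomalies, such conclusions have been argued on the assumption that a gapped wall is described by anyons or by a topological field theory~\cite{WS,GHOTY,CO}.
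Lattice results on torsion invariants, such as~\cite{Sopenko,YK}, typically assume that the state is invertible.
The closest results that assume only a gap are those of Kapustin and Sopenko~\cite{KS} and of Artymowicz, Kapustin and Yang~\cite{AKY}.
Their higher Hall conductances are invariant polynomials on the Lie algebra and correspond to the perturbative anomaly.
We do not regard that part of our theorem (Proposition~\ref{prop:local}) as essentially new.
These polynomials vanish for Witten's anomaly and for the parity anomaly, and to our knowledge neither anomaly had been shown to obstruct a gap.
In the Euclidean overlap formulation, Craig~\cite{Craig} and Yuan~\cite{Yuan} recently constructed gauge-invariant Weyl measures, the latter whenever the cubic and Witten anomalies cancel.
That problem concerns free fermions in a background field, and is complementary to ours.

As a warm-up, we sketch the argument for one $SU(2)$ doublet and $d=4$.
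Suppose that there is a gap.
Create a large instanton and anti-instanton on the side of positive mass, and drag the instanton across the wall.
We will show that the ground state can follow this process, which is generated by even operators and so preserves fermion parity.
At the end both instantons lie in free regions, where the lattice index theorem says that exactly one fermion has been gained or lost.
This is a contradiction.

The difficulty is that nothing is known about the gap once the gauge field is switched on.
Section~\ref{sec:vacua} shows that a vacuum vector is nevertheless defined up to a phase, for any gapped Hamiltonian.
The vacua form a line bundle over a family of gauge fields.
In Section~\ref{sec:main} we identify it, on one side of the wall, with the determinant line bundle of Atiyah and Singer~\cite{AS}, whose free lattice version was studied in~\cite{Adams00,BC}.
On the other side it is trivial.

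\section{Vacua in slowly varying gauge fields}\label{sec:vacua}

This section is about arbitrary gapped Hamiltonians.

We first explain the idea.
A gauge field varying on the scale $L$ changes each term of the Hamiltonian by $O(1/L)$.
The total change is large, but the change within a ball of radius $\rho$ is $O(\rho^d/L)$, which cannot close the gap if $\rho$ is a small power of $L$.
Each such ball thus has a well-defined ground state.
Quasi-adiabatic continuation~\cite{HW,BMNS} is local, so it produces one vector that agrees with all these states at once.
The use of quasi-adiabatic continuation along a path on which the gap may close goes back to Hastings~\cite{Hastings}; the vectors we obtain are also akin to Teufel's almost-stationary states~\cite{Teufel}.

A \emph{system} consists of the following data.
Each site $x\in\Z^d$ has a finite-dimensional $\Z_2$-graded Hilbert space with an even unitary representation $u_x$ of $G$, taken from a fixed finite list.
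Dimension one is allowed, so finite samples are included.
We write $\cA$ for the graded quasi-local algebra and $\cA_X$ for the subalgebra supported in $X$.
The interaction consists of even, self-adjoint, $G$-invariant terms $h_{x,r}$, $r=0,1,\dots$, supported in the Euclidean ball $B(x,r)$, with
\begin{equation}\label{eq:decay}
\|h_{x,r}\|\le J_k(1+r)^{-k}\qquad\text{for all }k.
\end{equation}
The term $h_{x,r}$ is \emph{centred} at $x$, and it \emph{lies in} a set if $B(x,r)$ does.

Let $\omega$ be an even, $G$-invariant ground state, with GNS space $\cH$, vector $\Omega$ and Hamiltonian $H$, so that $H\Omega=0$.
We say that it has \emph{gap at least $\Delta$} if
\[
H\ge\Delta\big(1-|\Omega\rangle\langle\Omega|\big).
\]
This condition does not exclude topological order in infinite volume.
Replacing $G$ by $G\times\Z_2$, we assume from now on that $G$ contains fermion parity.
A \emph{time reversal} is an on-site antilinear automorphism $T$ with $T^4=1$ that fixes every $h_{x,r}$ and every $u_x(g)$.
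When it is present we require $\omega\circ T=\bar\omega$, and write $\hat T$ for the antiunitary that implements it and fixes $\Omega$.

Fix $0<\beta<\sigma<1/(d+1)$.
Suppose that for infinitely many integers $L$ we are given a system with gap at least $\Delta$, where
\[
\Delta:=L^{-\beta},\qquad\rho:=L^{\sigma},
\]
and that the constants $J_k$ do not depend on $L$.
All statements are for large $L$.
A quantity is \emph{negligible} if it is $O(L^{-N})$ for every $N$, and $\approx$ denotes equality up to a negligible error in norm.
Estimates are uniform in lattice positions, in observables $a$ with $\|a\|\le1$, and in compact families of gauge fields.

\begin{lemma}\label{lem:LR}
Consider an interaction with bounds of the form~\eqref{eq:decay}.
Let $0\le b<b'$ and $|s|\le L^b$, and let $a\in\cA_X$ with $|X|$ polynomially bounded in $L$.
The evolution of $a$ for time $s$ changes negligibly if we discard any terms that do not lie within distance $L^{b'}$ of $X$.
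\end{lemma}
\begin{proof}
Put $\epsilon=(b'-b)/2$, and first keep only the terms with $r\le L^\epsilon$.
The Lieb-Robinson bound~\cite{NSY}, which holds for odd $a$ too, then bounds the part of the evolved observable beyond distance $\ell$ by $\exp(C|s|-\ell/2L^\epsilon)$ times a polynomial in $L$.
This proves the claim for the truncated interaction.
The terms with $r>L^\epsilon$ that meet a set of polynomial size have negligible total norm, so by Duhamel's formula they may be restored.
\end{proof}

A \emph{weak perturbation} is a sum $V=\sum v_{x,r}$ of even self-adjoint terms supported in $B(x,r)$, such that $\|v_{x,r}\|\le C_kL^{-1}(1+r)^{-k}$ for all $k$, and $v_{x,r}=0$ unless $B(x,r)$ meets $B(0,CL)$.
It is a bounded operator for each $L$.
Let $V^z$ be the sum of its terms that lie in $B(z,\rho)$.
Since $\|V^z\|=O(\rho^d/L)=o(\Delta)$, the operator $H+V^z$ has a unique ground state in $\cH$.
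We denote this state, which is even, by $\omega^z_V$.

Choose a real, odd, bounded and rapidly decreasing function $W$ with $\int W(s)e^{isE}ds=i/E$ for $|E|\ge1/2$, as in~\cite{BMNS}.
Define $U_V:=U(1)$ by
\[
\dot U(t)=iK(t)U(t),\quad U(0)=1,\quad K(t):=\int W(\Delta s)\,e^{is(H+tV)}Ve^{-is(H+tV)}\,ds.
\]
If $\|V\|\le\Delta/4$, then $H+tV$ has gap at least $\Delta/2$ for $0\le t\le1$, and first-order perturbation theory shows that
\begin{equation}\label{eq:transport}
U_V\Omega\text{ is the ground state of }H+V.
\end{equation}

\begin{lemma}\label{lem:local}
Let $V$ be a weak perturbation.
Up to a negligible error, $U_V$ is a unitary supported in $B(0,L^2)$, which can be chosen invariant under any subgroup of $G$ that fixes the terms of $V$.
If $b<b'<\sigma$ and $a$ is supported in $B(z,L^b)$, then
\[
U_V^*aU_V\approx U_{V^z}^*aU_{V^z},\qquad U_VaU_V^*\approx U_{V^z}aU_{V^z}^*,
\]
and these operators are supported in $B(z,L^{b'})$ up to a negligible error.
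\end{lemma}
\begin{proof}
We may assume $b>\beta$.
Put $\ell=L^b$ and write $K=\sum_xk_x$, where $k_x$ is the contribution of $\sum_rv_{x,r}$.
Define $k'_x$ by keeping only $r\le\ell/2$, and only those terms of $H+tV$ that lie in $B(x,\ell)$.
Times $|s|>L^{(\beta+b)/2}$ contribute negligibly, so Lemma~\ref{lem:LR} gives $k_x\approx k'_x$.
The $k_x$ with $|x|>L^2/2$ have negligible sum.
We may therefore replace $K$ by $K':=\sum_{|x|\le L^2/2}k'_x$, which proves the first assertion.

Each $k'_x$ is even, is supported in $B(x,\ell)$, and has norm $O(1/L\Delta)$.
An $n$-fold nested commutator of $a$ with operators $K'(t_j)$ is thus supported in $B(z,(2n+1)\ell)$ and has norm at most
\[
C_n\big(\ell^d/L\Delta\big)^n\le C_nL^{-n(1-(d+1)\sigma)}.
\]
The same bound holds for the $n$th remainder in the Dyson expansion of the evolved observable.
For fixed $n$ and large $L$, the preceding terms are supported in $B(z,L^{b'})$ and are the same for $V$ and $V^z$.
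Since $n$ is arbitrary, the claims about $U_V^*aU_V$ follow.
For $U_VaU_V^*$, reverse the path.
\end{proof}

We call a unit vector $\psi\in\cH$ a \emph{vacuum for $V$} if
\begin{enumerate}
\item[(V1)] $\psi\approx u\Omega$ for some unitary $u$ supported in $B(0,L^2)$;
\item[(V2)] $\langle\psi,a\psi\rangle\approx\omega_V^z(a)$ for every $b<\sigma$, every $z$, and every $a$ supported in $B(z,L^b)$.
\end{enumerate}

\begin{proposition}\label{prop:vacuum}
The vector $U_V\Omega$ is a vacuum for $V$, and every vacuum for $V$ is equal to it up to a phase and a negligible error.
\end{proposition}
\begin{proof}
By~\eqref{eq:transport}, the vector $U_{V^z}\Omega$ represents $\omega^z_V$.
The first claim then follows from Lemma~\ref{lem:local}.

Let $\psi$ be any vacuum and put $\phi=U_V^*\psi$.
For $a$ supported in $B(z,L^b)$, Lemma~\ref{lem:local} and (V2) give
\[
\langle\phi,a\phi\rangle\approx\omega^z_V(U_{V^z}aU_{V^z}^*)=\omega(a).
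\]
Moreover $\phi\approx u\Omega$ for a unitary $u$ supported in $B(0,L^2)$.
We have
\[
\langle u\Omega,Hu\Omega\rangle=\sum\big(\omega(u^*h_{x,r}u)-\omega(h_{x,r})\big),
\]
where the sum is over the terms that meet $B(0,L^2)$.
Those with $r>L^\beta$ have negligible total norm.
There are polynomially many others, and each contributes negligibly.
So $u\Omega$ has negligible energy.
The gap implies that its component orthogonal to $\Omega$ is negligible.
\end{proof}

We now turn to gauge fields, placing the site $x$ at the point $x/L\in\R^d$.
A map $g\colon\Z^d\to G$ acts on $\cA$ by an on-site automorphism.
If $g$ is equal to a constant $g_\infty$ outside a finite set, it is implemented by
\[
\hat g:=\Big(\prod_xu_x\big(g(x)g_\infty^{-1}\big)\Big)\hat g_\infty,
\]
where $\hat g_\infty$ is normalised to fix $\Omega$.
This is a unitary representation.

Let $A$ be a smooth compactly supported gauge potential on $\R^d$.
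Define $h_{x,r}(A)$ by acting on $h_{x,r}$, at each site $y$, with the parallel transport of $A$ along the segment from $x/L$ to $y/L$.
Since $h_{x,r}$ is $G$-invariant, a gauge transformation $g$ gives
\begin{equation}\label{eq:cov}
h_{x,r}(A^g)=g\big(h_{x,r}(A)\big).
\end{equation}
Also $\|h_{x,r}(A)-h_{x,r}\|\le CL^{-1}(1+r)^{d+1}\|h_{x,r}\|$.
Hence $V_A:=\sum(h_{x,r}(A)-h_{x,r})$ is a weak perturbation.
We write $U_A$ and $\omega_A^z$, and speak of vacua for $A$.
The state $\omega^z_A$ depends only on the restriction of $A$ to the ball of radius $\rho/L$ about $z/L$.

\begin{lemma}\label{lem:cov}
Let $g$ be a smooth gauge transformation, with bounded derivative, on a ball of fixed radius about $z/L$.
Then $\omega^z_{A^g}(g(a))\approx\omega_A^z(a)$ for $a$ supported in $B(z,L^b)$, $b<\sigma$.
Consequently, if $g$ is smooth on $\R^d$ and constant near infinity, $\hat g$ takes vacua for $A$ to vacua for $A^g$.
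\end{lemma}
\begin{proof}
By cutting off the logarithm of $g(y/L)g(z/L)^{-1}$, we find a lattice gauge transformation $g'$ that equals $g$ on $B(z,\rho)$, is constant outside $B(z,2\rho)$, and has Lipschitz constant $O(1/L)$.
Applying it term by term, we get
\[
\hat g'(H+V_A^z)\hat g'^*=H+V',
\]
where $V'$ is a weak perturbation of norm $O(\rho^d/L)$.
By~\eqref{eq:cov}, $(V')^z=V^z_{A^g}$.
The ground state of $H+V'$ is $\omega^z_A\circ g'^{-1}$.
By~\eqref{eq:transport} and Proposition~\ref{prop:vacuum} it is represented by a vacuum for $V'$, and (V2) for this vacuum is the first assertion.
The second follows, since $\hat g$ preserves (V1).
\end{proof}

A \emph{family of gauge fields} over a compact manifold $B$ is a principal $G$-bundle $\cP\to B\times\R^d$ with a connection along $\R^d$, identified outside a compact subset of $\R^d$ with the pull-back of a bundle $Q\to B$ and its trivial connection.
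It is \emph{neutral} if, for each point of $B$, the identification near infinity extends to a bundle isomorphism over all of $\R^d$.
Over the members of a finite cover of $B$, a neutral family is described by compactly supported potentials $A_i$, related by transition functions $g_{ij}$ that are constant near infinity.
The unitaries $\hat g_{ij}$ define a Hilbert bundle $\mathbf H\to B$ with fibre $\cH$.
By Lemma~\ref{lem:cov}, the notion of a vacuum in $\mathbf H$ does not depend on $i$.

\begin{theorem}\label{thm:line}
For a neutral family there is a continuous line subbundle $\cL\subset\mathbf H$ whose unit vectors are vacua.
Its isomorphism class is independent of choices and invariant under homotopies of the family.
If there is a time reversal, the same holds for $\cL$ with the real structure given by $\hat T$.
\end{theorem}
\begin{proof}
The vectors $\psi_i=U_{A_i}\Omega$ are continuous local sections of $\mathbf H$.
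By Proposition~\ref{prop:vacuum}, they agree on overlaps up to phases and negligible errors.
For a partition of unity $(\chi_i)$, the operator $\sum\chi_i|\psi_i\rangle\langle\psi_i|$ is therefore close to a projection of rank one.
Let $\cL$ be its top eigenspace.
Any two line subbundles consisting of vacua are close, so orthogonal projection identifies them.
Homotopy invariance follows by applying the construction over $B\times[0,1]$.

A time reversal fixes $V_A$ and sends $K$ to $-K$, because $W$ is real and odd.
Hence $\hat T\psi_i=\psi_i$.
Since $\hat T$ commutes with every $\hat g$, the whole construction respects it.
\end{proof}

\section{The main theorem}\label{sec:main}

\subsection{Notation}

For even $d$, let $\gamma_0,\dots,\gamma_d$ be anticommuting hermitian involutions on $S=\C^{2^{d/2}}$.
For odd $d$, let $(S',\gamma'_j)$ be these data in dimension $d-1$, and use the Pauli matrices to set
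\[
S=S'\otimes\C^2,\quad\gamma_j=\gamma_j'\otimes\sigma_1\ \ (j<d),\quad\gamma_d=1\otimes\sigma_2,\quad\gamma=1\otimes\sigma_3.
\]
The Wilson Hamiltonian $h_m$ is the nearest-neighbour operator with symbol
\[
h_m(k)=\sum_{j=1}^d\gamma_j\sin k_j+\gamma_0\Big(m+\sum_{j=1}^d(1-\cos k_j)\Big).
\]
We let it act on functions with values in $S\otimes R$, with $\gamma_1$ replaced by $-\gamma_1$ on $R_-$.

A \emph{Wilson site} carries the Fock space of $S\otimes R$.
We normalise $u_x(g)$ to be the natural action times $(\det_Rg)^{-\dim S/2}$.
The \emph{Wilson term} centred at $x$ is the part of the second quantisation $d\Gamma(h_m)$ formed by the on-site term at $x$ and the hoppings between $x$ and the sites $x+e_j$.
For odd $d$, time reversal acts on annihilation operators by $Tc(f)=c(\zeta\gamma f)^*$, with a fixed $\zeta\in\{1,i\}$.
It fixes $u_x(g)$ and the Wilson terms.
Its square is the identity or fermion parity, according to $\zeta$.

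Let $O_\pm\subset\R^d$ be the unit balls about $\pm2e_1$.
A \emph{domain-wall system of size $L$} is a system whose sites in $LO_\pm$ are Wilson sites, and whose terms centred there are the Wilson terms with $m=\pm1$.
For odd $d$ it must have a time reversal extending the one above.
We also allow $LO_+$ to be empty, that is, to have $R=0$.
Nothing is assumed outside the two balls.

Until the end of the proof of Theorem~\ref{thm:main}, the gapped systems of Section~\ref{sec:vacua} are domain-wall systems of size $L$.

\subsection{Free regions}

We first check that the rest of the system cannot influence a ground state deep inside a free region.

\begin{lemma}\label{lem:free}
Let $h$ be a nearest-neighbour one-particle Hamiltonian on a finite union of lattice tori, with $1/2\le|h|\le C$, and let $\Phi$ be the ground state of $d\Gamma(h)$.
Let $X$ be a set of polynomially many sites, and let $\epsilon>0$.
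Suppose that another interaction satisfying~\eqref{eq:decay} has the same sites as $d\Gamma(h)$ in the $L^\epsilon$-neighbourhood of $X$, and the same terms centred there.
Then any of its ground states $\omega'$ satisfies $\omega'(a)\approx\langle\Phi,a\Phi\rangle$ for $a\in\cA_X$.
\end{lemma}
\begin{proof}
Let $p$ be the negative spectral projection of $h$, whose kernel decays exponentially.
Let $X_1$ be the $L^\epsilon/2$-neighbourhood of $X$, and let $(\Omega',H')$ be the GNS data of $\omega'$.

Choose a Schwartz function $\varphi$ such that $F(E)=\int\overline{\varphi(s)}e^{isE}ds$ equals $0$ for $E\le0$ and $1$ on $[1/2,C]$.
For $f$ supported in $X_1$, integrate the time evolution of $c(f)$ against $\varphi$.
In the free system the result is $c((1-p)f)$.
In the other system it sends $\Omega'$ to $\overline{F}(-H')c(f)\Omega'=0$.
By Lemma~\ref{lem:LR}, both results are approximated by the same local operator.
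Hence $pf\approx0$ implies $c(f)\Omega'\approx0$.
Similarly, $pf\approx f$ implies $c(f)^*\Omega'\approx0$.

The number $\theta=\|1_{X_1^c}p1_X\|$ is negligible.
Choose a negligible $\delta>0$ such that $\theta/\delta$ is also negligible.
Take orthonormal eigenvectors of $p1_Xp$ and of $(1-p)1_X(1-p)$ for all eigenvalues greater than $\delta$.
There are $O(|X|)$ of them, and each has norm at most $\theta/\delta$ outside $X_1$.
Every unit vector supported in $X$ is within $\sqrt{2\delta}$ of their span.
Restrict these eigenvectors to $X_1$ and orthonormalise them, which changes them negligibly, and let $N$ be the span of the resulting modes.

By the previous paragraphs, each of these modes is filled in both states or empty in both states, up to a negligible probability.
So the two states agree negligibly closely on the algebra generated by $N$.
Finally, a one-particle unitary $w\approx1$ on $X_1$ carries the functions supported in $X$ into $N$.
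Its second quantisation is also $\approx1$, as $|X_1|$ is polynomially bounded.
\end{proof}

\subsection{The lattice index of a family}

Let $\T=\R^d/4\Z^d$, with lattice spacing $1/L$.
A hermitian bundle $E\to\T$ with smooth connection defines, by parallel transport along links, a Wilson Hamiltonian $h_m^E$ on sections of $S\otimes E$.
For large $L$ we have $|h_m^E|\ge1/2$ when $m=-1$ or $1\le m\le3$, since $h_m(k)^2\ge1$ and the covariant shifts commute up to $O(L^{-2})$; see~\cite{HJL}.
Let $p_m^E$ be its negative spectral projection, and put $M=(4L)^d\dim S/2$.
We use the lattice index theorem~\cite{Adams01,Yamashita,Kubota}: for even $d$ and large $L$,
\begin{equation}\label{eq:index}
\rank p_m^E-M\rank E=\begin{cases}\varepsilon\Ind D_E&\text{if }m=-1,\\0&\text{if }1\le m\le3,\end{cases}
\end{equation}
where the sign $\varepsilon$ depends only on conventions and is reversed by $\gamma_1\mapsto-\gamma_1$.

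Let $\cP$ be a principal $G$-bundle on $B\times S^d$.
Pull it back to $B\times\T$ by collapsing the complement of a ball, and choose a connection along $\T$.
The Fock spaces of the Wilson sites form a bundle over $B$, and the free ground states form a line subbundle $\cD_m(\cP)$.
For odd $d$, time reversal gives it a real structure.
For even $d$, let $\Ind_R\cP\in K(B)$ be the index of the family of Dirac operators on $S^d$ twisted by $R_+-R_-$.

\begin{proposition}\label{prop:family}
For even $d$, the bundle $\cD_{1}(\cP)$ is trivial and $\cD_{-1}(\cP)\cong(\det\Ind_R\cP)^{\varepsilon}$.
For odd $d$ and $B=S^1$, the real line bundle in $\cD_1(\cP)$ is trivial, and that in $\cD_{-1}(\cP)$ is trivial if and only if $Z_R=1$ for $\cP$.
\end{proposition}
\begin{proof}
We treat $R_+$ and $R_-$ separately.
Let $E$ be the associated vector bundle and $E_0$ its restriction to $B\times\{\mathrm{pt}\}$.

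Let $d$ be even.
By Bott periodicity and the families index theorem,
\[
[E]=[E_0]\boxtimes1+(\Ind D_E)\boxtimes\mathsf b,
\]
where $\mathsf b\in K(\T)$ is the Bott class, of rank zero and index one.
This equality is realised by an isomorphism of direct sums.
For large $L$ the Wilson Hamiltonians remain invertible along a linear interpolation of the connections on its two sides.
On an exterior product, $p_m$ is the identity on the factor from $B$, so~\eqref{eq:index} applies.
We obtain $[p^E_1]=M[E_0]$ and $[p^E_{-1}]=M[E_0]+\varepsilon\Ind D_E$ in $K(B)$.
The ground state line is $\det p_m^E\otimes(\det E_0)^{-M}$, where the second factor comes from the normalisation of $u_x$.
This proves the first assertion.

Let $d$ be odd.
Then $h_m^E$ is off-diagonal with respect to $\gamma$.
Let $q$ be its lower left block and $\tilde q$ the unitary part of $q$.
The ground state $\Phi$ fills the graph of $-\tilde q$.
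Let $\Xi_\pm$ be the vectors that fill the subspaces $\gamma=\pm1$.
They are gauge invariant, time reversal exchanges them up to constants, and
\[
\langle\Xi_-,\Phi\rangle=\det(-\tilde q)\langle\Xi_+,\Phi\rangle\ne0.
\]
If $\Phi$ is fixed by time reversal, the left side is a constant times $\overline{\langle\Xi_+,\Phi\rangle}$.
The phase of $\langle\Xi_+,\Phi\rangle^{-2}$ is then a constant times $\det\tilde q$.
So the real line bundle is trivial exactly when $\det q$ has even winding number along $B$.

As before, for large $L$ this winding number is additive and respects any given relation in $K(S^1\times\T)$.
It vanishes on bundles pulled back from $\T$.
The class $[E]-\rank E$ is the top Bott class times the index of $D_E$ on $S^d\times S^1$.
The top Bott class is $\mathsf b'\boxtimes([\lambda]-1)$, where $\mathsf b'$ is the Bott class in the first $d-1$ coordinates, and the line bundle $\lambda$ has holonomy $e^{i\vartheta}$ along the last coordinate over the point $\vartheta\in S^1$.

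It thus suffices to compute the winding number for $E=E'\boxtimes\lambda$.
The last momentum $k$ takes the values $(2\pi j+\vartheta)/4L$, which together sweep the circle once, and
\[
q(k)=h^{E'}_{m+1-\cos k}+i\sin k.
\]
Its eigenvalues lie in the upper half-plane for $0<k<\pi$, and in the lower half-plane for $\pi<k<2\pi$.
The winding number is therefore $\rank p^{E'}_{m+2}-\rank p^{E'}_m$ up to sign.
By~\eqref{eq:index} in dimension $d-1$, this is $\pm\Ind D_{E'}$ for $m=-1$ and zero for $m=1$.
\end{proof}

\subsection{Excision}

For $0<t<1$, let $Y_t$ be the union of the closed balls of radius $t$ about $\pm2e_1$.

\begin{proposition}\label{prop:excision}
Suppose that a neutral family is identified with the pull-back of $Q$ outside $Y_{1/2}$.
Let $\cP_\pm\to B\times S^d$ be the bundles defined by its restrictions to $O_\pm$.
Then
\[
\cL\cong\cD_{1}(\cP_+)\otimes\cD_{-1}(\cP_-),
\]
compatibly with the real structures if $d$ is odd.
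\end{proposition}
\begin{proof}
Embed $O_\pm$ in two copies of $\T$, carrying free fermions of mass $\pm1$.
Let $\cF$ be the total Fock space and $\Phi_0$ the ground state without gauge field.
It is $G$-invariant by our normalisation, and we normalise time reversal to fix it.
Let $X$ and $X'$ be the sets of sites in $LY_{0.6}$ and $LY_{0.9}$.

We use Uhlmann's theorem~\cite{Uhlmann}: if unit vectors in $\cH_1\otimes\cH_2$ and $\cH_1\otimes\cH_2'$ have reduced states on $\cH_1$ at norm distance $\delta$, then some contraction $\cH_2\to\cH_2'$ takes the first to within $\sqrt\delta$ of the second.
It can be chosen unitary if $\cH_2=\cH_2'$ is finite-dimensional.

By Lemma~\ref{lem:free}, $\Omega$ and $\Phi_0$ agree negligibly closely on the matrix algebra $\cA_{X'}$.
So there is an $\cA_{X'}$-linear contraction
\[
\iota\colon\cF\to\cH,\qquad\iota\Phi_0\approx\Omega.
\]
After averaging, $\iota$ commutes with $G$ and with time reversal.
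It then intertwines all lattice gauge transformations that are constant outside $X'$.
Locally on $B$, choose frames of $\cP$ at the lattice sites that come from a single frame of $Q$ outside $Y_{1/2}$.
In these frames $\iota$ defines a continuous map from the Fock bundle to $\mathbf H$, independent of the choice.
We claim that it takes each unit ground state $\Phi$ of the family to a vacuum, up to a negligible error.
Orthogonal projection onto $\cL$ then gives the isomorphism.

Lemma~\ref{lem:free}, applied on the tori, shows that $\Phi$ and $\Phi_0$ agree negligibly closely outside $X$.
As both have definite parity, they agree likewise on the commutant of $\cA_X$.
By Uhlmann's theorem, $\Phi\approx u\Phi_0$ for a unitary $u\in\cA_X$.
Hence $\iota\Phi\approx u\Omega$.
The change from our frames to a smooth gauge with potential $A$ is a lattice gauge transformation that is constant outside $B(0,CL)$, so (V1) holds.

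Since $\iota\Phi$ has definite parity, we need to check (V2) only for even observables.
If $z/L\notin Y_{0.8}$, then $u\Omega$ agrees with $\omega$ near $z$.
Near $z/L$ the change of frame is smooth and transforms $A$ to zero, so (V2) follows from Lemma~\ref{lem:cov}.
If $z/L\in Y_{0.8}$, we use that $u\Omega$ agrees negligibly closely with $u\Phi_0\approx\Phi$ on $\cA_{X'}$.
In the smooth gauge, $H+V_A^z$ and the free Hamiltonian of the family have the same terms centred in $B(z,\rho-1)$.
Now (V2) follows from Lemma~\ref{lem:free}.
\end{proof}

\subsection{The local anomaly}

The topology of $\cL$ does not detect every perturbative anomaly; it misses the cubic $U(1)$ anomaly, for example.
We recover these from the conservation of charge.

\begin{proposition}\label{prop:local}
If $d=2n$, then $\tr_{R_+}X^{n+1}=\tr_{R_-}X^{n+1}$ for every $X$ in the Lie algebra of $G$.
\end{proposition}
\begin{proof}
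An invariant polynomial is determined by its values on the generators of homomorphisms $U(1)\to G$.
Fix such a homomorphism, and let $N_z$ be the corresponding charge at the site $z$.
For a $U(1)$ potential $A$, put $n_z(A)=\omega_A^z(N_z)$.
By Lemma~\ref{lem:cov}, this depends only on $dA$ near $z/L$, up to a negligible error.
By Lemma~\ref{lem:local} and Proposition~\ref{prop:vacuum}, a vacuum for $A$ is obtained from $\Omega$ by a charge-conserving unitary in $B(0,L^2)$.
Thus
\begin{equation}\label{eq:charge}
\sum_{|z|\le L^2}n_z(A)\approx\sum_{|z|\le L^2}\omega(N_z).
\end{equation}

Write points of $\R^d$ as $(w_1,\dots,w_n)$ with $w_j\in\R^2$.
Let $f$ be a two-form on $\R^2$ of integral $2\pi$, supported in the disc of radius $1/4n$.
Choose a compactly supported one-form $\alpha$ on $\R^2$ with $d\alpha=f(w_1+2e_1)-f(w_1-2e_1)$.
Put $A_1=\chi(w_2,\dots,w_n)\alpha(w_1)$, where $\chi$ has compact support and equals $1$ on the ball of radius $2$.
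For $j\ge2$, choose a compactly supported $A_j$ with $dA_j=f(w_j)$ on a neighbourhood of $O_\pm$ and of the support of $A_1$.
The common intersection of the supports of $dA_1,\dots,dA_n$ lies in $Y_{1/4}$.

For $I\subset\{1,\dots,n\}$ put $A_I=\sum_{j\in I}A_j$, and define
\[
\nu_z:=\sum_I(-1)^{n-|I|}n_z(A_I).
\]
By~\eqref{eq:charge}, $\sum_{|z|\le L^2}\nu_z\approx0$.
If $z/L\notin Y_{1/2}$, some $dA_j$ vanishes on a ball of fixed radius about $z/L$.
The terms of $\nu_z$ then cancel in pairs, and $\nu_z\approx0$.

On $O_-$, the potential $A_I$ is gauge equivalent to a connection on a line bundle $\lambda_I\to\T$ with curvature $\sum_{j\in I}f(w_j)$, in coordinates centred at $-2e_1$.
By Lemma~\ref{lem:free}, for $z/L\in O_-\cap Y_{1/2}$ we may compute $\nu_z$ from the free ground states on $\T$.
By the same lemma and the same cancellation, the analogous quantity is negligible on the rest of $\T$.
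So $O_-$ contributes the alternating sum of the total charges of these free states.
By~\eqref{eq:index}, a component of $R_\pm$ of charge $e$ has total charge $\pm\varepsilon e\Ind D_{\lambda_I^e}$.
With a suitable orientation, this index is $e^n$ if $|I|=n$ and is zero otherwise.
The ball $O_+$ contributes zero, again by~\eqref{eq:index}.
Hence the integer $\sum_{R_+}e^{n+1}-\sum_{R_-}e^{n+1}$ is negligible, and so it vanishes.
\end{proof}

\subsection{Main theorem}

\begin{theorem}\label{thm:main}
Let $d\ge2$, let $R$ be anomalous, and let $0<\beta<1/(d+1)$.
There is a constant $L_0$, depending only on $d$, $G$, $R$, $\beta$, the constants $J_k$ and the list of site representations, with the following property.
For $L\ge L_0$, no domain-wall system of size $L$ has a symmetric ground state with gap at least $L^{-\beta}$.

In particular, a symmetric system that consists of Wilson fermions of mass $\pm1$ in the half-spaces $\pm x_1>w$, and is arbitrary in between, has no gapped symmetric ground state.
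\end{theorem}

Here \emph{symmetric} means invariant under $G$ and fermion parity, and also under time reversal if $d$ is odd.

\begin{proof}
Otherwise there are such systems for infinitely many $L$, and all the results above apply.
We will show that $Z_R$ is identically $1$.

Let $\cP$ be any principal $G$-bundle on $B\times S^d$, with $B$ a compact manifold.
Represent it by a family of gauge fields concentrated in a small ball.
Place this family and its mirror image in disjoint small balls in $O_+\cap Y_{1/2}$.
The resulting family is neutral, because a reflection acts on $\pi_d(BG)$ by inversion.
Keeping the mirror image fixed, move the first ball into $O_-\cap Y_{1/2}$.
By Theorem~\ref{thm:line}, this does not change $\cL$.
By Propositions~\ref{prop:family} and~\ref{prop:excision}, $\cL$ is trivial at the start and is isomorphic to $\cD_{-1}(\cP)$ at the end.

For odd $d$, take $B=S^1$.
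The isomorphisms respect the real structures, so Proposition~\ref{prop:family} gives $Z_R=1$.

For even $d$, we have shown that
\begin{equation}\label{eq:c1}
c_1(\Ind_R\cP)=0\in H^2(B;\Z)
\end{equation}
for all $B$ and $\cP$.
First take $B=\R P^2$, and let $\cP$ be a fixed bundle on $S^d$ twisted by fermion parity along the non-trivial loop in $B$.
The family index is then the numerical index times the non-trivial complex line bundle on $\R P^2$.
So~\eqref{eq:c1} shows that the numerical index of $R_+-R_-$ on $S^d$ is always even.

Now take any bundle with connection on $S^d\times S^1$.
It defines a loop in $\mathrm{Map}(S^d,BG)$.
The fundamental groups of this space are finite, because $\pi_0(G)$ is finite and so is $\pi_d(G)$ for even $d$.
The loop therefore extends to a Moore space $S^1\cup_kD^2$ with $k\ge1$.
Thickening this space, we extend the bundle and its connection over $B\times S^d$, where $B\supset S^1$ is a compact manifold with $H^1(B;\R)=0$.

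We use the theorem of Bismut and Freed~\cite{BF}.
The line bundle $\det\Ind_R\cP$ has a connection whose curvature is a constant times the two-form part of $\int_{S^d}\hat A\,\mathrm{ch}(R_+-R_-)$.
Its holonomy around $S^1$ is the adiabatic limit of $Z_R^{-1}$, up to a factor $(-1)^{\Ind}$ that depends on the spin structure of the circle.
That factor is $1$, as we have just seen.
The Pontryagin forms of our product metrics vanish, and by Proposition~\ref{prop:local} so does the Chern character form of degree $d+2$.
Hence the connection is flat, and the Atiyah-Patodi-Singer theorem on a cylinder shows that $Z_R$ is independent of the length of the circle.
A flat unitary line bundle with $c_1=0$ on a space with $H^1(B;\R)=0$ has trivial holonomy.
By~\eqref{eq:c1}, we conclude that $Z_R=1$.

The last assertion follows because such a system is a domain-wall system of every large size.
\end{proof}

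\begin{corollary}\label{cor}
Let $d=4$, and suppose that the infinite wall has a gapped symmetric ground state.
Then the cubic anomaly of $R_+-R_-$ vanishes, and its index is even for every $G$-bundle on $S^4$.
If the symmetry group, before parity is adjoined, is connected and simply connected, then $\exp2\pi i(\xi(D_{R_+})-\xi(D_{R_-}))=1$ for every gauge field of that group on every closed spin five-manifold.
\end{corollary}
\begin{proof}
The first assertion was obtained above.
A simply connected compact group $G$ is semisimple, so $\mathrm{ch}_1$ vanishes as well as $\mathrm{ch}_3$.
By~\cite{APS}, the exponentiated eta invariant is then a character of $\Omega_5^{\mathrm{Spin}}(BG)$.
Since $BG$ is $3$-connected and $\Omega_5^{\mathrm{Spin}}=0$, this group is generated by bundles on $S^5$.
Each of these is bordant to a bundle on $S^4\times S^1$, by taking a connected sum.
\end{proof}

\begin{remark}
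If $LO_+$ is empty and the system is finite, the theorem concerns a sample with an arbitrary symmetric boundary.
A unique ground state is automatically symmetric, so~\eqref{eq:bound} bounds the difference of the two lowest eigenvalues, counted with multiplicity.
\end{remark}

\begin{remark}
For Witten's anomaly and for class CI, the bulk need not be free.
Suppose that in each $LO_\pm$ the terms agree exactly, and the state up to a negligible error, with those of an interacting bulk.
Suppose also that this bulk is joined to the Wilson bulk by a path of symmetric systems with a uniform gap, uniform bounds~\eqref{eq:decay}, continuous terms and weak-$*$ continuous states.
The families that detect these two anomalies are neutral by themselves and have trivial $Q$, so they need no mirror image.
When such a family sits in $O_\pm$, the transition functions of $\cL$ are close to $\omega(U_{A_i}^*\hat g_{ij}U_{A_j})$.
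By the proof of Lemma~\ref{lem:local}, these numbers are determined by the bulk up to a negligible error.
They vary continuously along the path, so $\cL$ has the same class as for free fermions.
\end{remark}

We close with two problems.
First, our method does not see gravitational anomalies, and we do not claim that $Z_R=1$ is sufficient for a gap.
For $d=4$ and $G=U(1)$, the charges $3,4,5,-6$ have $\sum e^3=0$ but $\sum e\ne0$.
We expect that this wall cannot be gapped either, but we cannot prove it.
Second, free edge modes on a sample of size $L$ suggest that the optimal exponent in~\eqref{eq:bound} is $1$ rather than $1/(d+1)$.
It would be interesting to know whether this holds for every interaction.

\end{document}
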